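\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ld}{\mathcal L^d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\id}{\mathbf{id}}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}

\title{A derivation of linearized cohesive and Griffith energies\\ from nonlinear models}
\author{Claude}
\date{Autonomous unpublished manuscript}

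\begin{document}
\maketitle

\begin{abstract}
We determine the small strain $\Gamma$-limit of frame indifferent fracture energies with a bounded cohesive law, in every dimension and without constraints on deformations or cracks. The limit is defined on pairs of a Caccioppoli partition and a $GBD$ displacement. Its bulk, Cantor and segmentation terms are explicit. Its surface density is given by a cell problem involving finite rotations, and for Dugdale's law we prove that it is strictly smaller than formal linearization predicts. The linear Griffith energy is obtained exactly when the critical crack opening is negligible compared with the elastic displacements.
\end{abstract}

\tableofcontents

\section{Introduction}

In the variational theory of fracture \cite{FM}, cracks result from a balance between stored and surface energy. Griffith's model charges every crack by its area. In the cohesive models of Dugdale \cite{Du} and Barenblatt \cite{Ba}, the cost grows with the opening and approaches Griffith's value only for large openings. Both kinds of model are mostly used with linearized kinematics, and one would like to know whether this is consistent with a frame indifferent description.

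For elastic bodies the answer was given by Dal Maso, Negri and Percivale \cite{DNP}, using the rigidity estimate of \cite{FJM}. Growth of order $p>1$ is treated in \cite{ADD}. Friedrich \cite{F1} obtained the corresponding theorem for Griffith's energy in the plane, under a uniform bound on the deformations and their gradients, by means of the rigidity result of \cite{FS}. He showed that the limit involves a partition of the body and a segmentation energy. Higher dimensions were reached in \cite{F2} after adding a second gradient term; see \cite{ADF,FSS} for non-interpenetration and for evolutions. All these results on fracture rely on a bound for the area of the crack.

Here we extend the compactness and $\Gamma$-convergence theorem of \cite{F1} to the energies
\[
\frac1\eps\int_\Omega W(\nabla y)\,dx+\int_{J_y}g\Big(\frac{|[y]|}{\sqrt\eps}\Big)\,d\Hs^{d-1},
\]
where $g$ is bounded and concave with finite initial slope. The choice $g(t)=\min\{t/\rho,1\}$ occurs in \cite{F1} as an auxiliary functional. We work in every dimension, without constraints or regularization, and $W$ need only grow linearly. The energy then bounds neither the area of the crack nor the integral of its opening.

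The main new phenomenon is that \emph{geometric nonlinearity survives in the limit}. Grains of diameter $\sqrt\eps$ can turn through finite angles at a cost comparable to the other terms. We show that this has no effect in the bulk, where we find the infimal convolution familiar from scalar relaxation \cite{BBB}, and no effect on the segmentation energy. Along a cohesive crack, however, it can strictly lower the energy. By \cite{FPS}, no such gain is possible with infinitesimal rotations. When the critical opening is $o(\sqrt\eps)$ the effect disappears, and we recover the limit of \cite{F1}.

We do not identify the limit for nonconstant laws with infinite initial slope, and we have no closed formula for the surface density in general. As in \cite{F1}, interpenetration is not excluded.

Section 2 contains the results. In Section 3 we prove a rigidity estimate which ignores a set of small Hausdorff content, and use it to remove large jumps. The use of segments follows \cite{CCF}, the lifting of paths goes back to the theory of quasi-isometries \cite{Jo}, and the removal procedure is modelled on \cite{CCI,CCS}. We also need a form of Bouchitt\'e's vanishing mass conjecture, which Gennaioli and Rindler \cite{GR} established for first order constraints. Since strains satisfy a second order constraint, we include a proof, based on \cite{DPR}. Section 4 gives compactness, by a grouping of cubes in the spirit of \cite{CC2}. In Section 5 we show that different components of the limiting partition are separated by a complete crack. Section 6 contains the $\Gamma$-limit, the analysis of the surface density, and the brittle limit.

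\section{The model and main results}

\subsection{The nonlinear model}

Let $d\ge2$ and let $\Omega\subset\R^d$ be a bounded Lipschitz domain. We abbreviate $\Hs=\Hs^{d-1}$ and $D(F)=\dist(F,SO(d))$. Let $W:\R^{d\times d}\to[0,\infty]$ be a Borel function which is $C^2$ near $\Id$ and satisfies $W(\Id)=0$, $W(RF)=W(F)$ for $R\in SO(d)$, and
\begin{equation}\label{W}
W(F)\ge c\min\{D(F)^2,D(F)\}
\end{equation}
for some $c>0$. Let $Q$ be the quadratic form of the Hessian of $W$ at $\Id$.

A \emph{cohesive law} is a concave function $g:[0,\infty)\to[0,1]$ with $g(0)=0$, $\lim_{t\to\infty}g(t)=1$ and $\sigma:=g'(0)<\infty$. It is nondecreasing and subadditive, and
\begin{equation}\label{g}
g(s)\min\{t/s,1\}\le g(t)\le\sigma t\qquad(s,t>0).
\end{equation}
We fix $\eps_k\to0$, put $\delta_k=\sqrt{\eps_k}$, and define on $SBV(\Omega;\R^d)$
\begin{equation}\label{Ek}
\cE_k(y)=\frac1{\eps_k}\int_\Omega W(\nabla y)\,dx+\int_{J_y}g\big(|[y]|/\delta_k\big)\,d\Hs .
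\end{equation}

\subsection{Compactness and limiting configurations}

Let $\mathcal D$ be the set of pairs $(u,\cP)$, where $u\in GBD(\Omega)$ and $\cP=(P_j)_j$ is a Caccioppoli partition of $\Omega$ into sets of positive measure. Write $\partial\cP=\Omega\cap\bigcup_j\partial^*P_j$. For affine maps let $|a|=|\nabla a|+|a(0)|$.

\begin{definition}\label{conv}
We write $y_k\to(u,\cP)$ if there are rigid motions $T_j^k$ such that
\begin{itemize}
\item[(i)] $\delta_k^{-1}\big((T^k_j)^{-1}\circ y_k-\id\big)\to u$ in measure on $P_j$ for every $j$;
\item[(ii)] $\delta_k^{-1}|T^k_i-T^k_j|\to\infty$ for $i\ne j$.
\end{itemize}
\end{definition}

Condition (ii) corresponds to the coarsest partition of \cite{F1}, and our $u$ is the field denoted there by $\nabla T^Tu$. If components of two limits of the same sequence overlap in positive measure, their motions differ by $O(\delta_k)$. Hence $\cP$ is unique, and $u$ is unique up to an infinitesimal rigid motion on each $P_j$.

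\begin{theorem}\label{comp}
If $\sup_k\cE_k(y_k)<\infty$, then a subsequence converges to some $(u,\cP)\in\mathcal D$.
\end{theorem}

\subsection{The limiting model and $\Gamma$-convergence}

For a symmetric matrix $B$ let $|B|_*$ be the sum of the moduli of its eigenvalues, and set
\[
f(A)=\min\big\{\tfrac12Q(A-B)+\sigma|B|_*:\ B\in\R^{d\times d}_{\rm sym}\big\}.
\]
For $b\in\R^d$ and $\nu\in S^{d-1}$ define
\begin{equation}\label{cell}
\hat g(b,\nu)=\inf\ \frac1{\ell^{d-1}}\int_{J_y\cap\bar q}g(|[y]|)\,d\Hs .
\end{equation}
The infimum runs over all cubes $q$ centred at $0$, of any side $\ell$, with two faces normal to $\nu$, and over all $y\in SBV_{\rm loc}(\R^d;\R^d)$ with
\[
\nabla y\in SO(d)\ \text{ a.e.},\qquad y=\id+b\chi_{\{x\cdot\nu>0\}}\ \text{ outside }q .
\]
With $e(u)$ the approximate symmetric gradient and $E^cu$ the Cantor part, the limiting energy is
\[
\cE(u,\cP)=\int_\Omega f(e(u))\,dx+\sigma|E^cu|_*(\Omega)+\int_{J_u\setminus\partial\cP}\hat g([u],\nu_u)\,d\Hs+\Hs(\partial\cP).
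\]

\begin{theorem}\label{gamma}
Let $g$ be any cohesive law and $(u,\cP)\in\mathcal D$.
\begin{itemize}
\item[(i)] If $y_k\to(u,\cP)$, then $\liminf_k\cE_k(y_k)\ge\cE(u,\cP)$.
\item[(ii)] There are $y_k\to(u,\cP)$ with $\cE_k(y_k)\to\cE(u,\cP)$. For any prescribed rigid motions $T_j$ one can arrange that $T^k_j\to T_j$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{dens}
The function $\hat g$ is continuous and $\hat g(b,\nu)\le g(|b|)$. Moreover:
\begin{itemize}
\item[(i)] $\hat g(t\nu,\nu)=g(t)$ for $t\ge0$.
\item[(ii)] $\hat g(b,\nu)\to1$ as $|b|\to\infty$.
\item[(iii)] For Dugdale's law $g(t)=\min\{t/\rho,1\}$ one has $\hat g(b,\nu)<g(|b|)$ if $b\perp\nu$ and $|b|=\rho$.
\end{itemize}
\end{theorem}

\subsection{Application: The brittle limit}

\begin{theorem}\label{brittle}
In \eqref{Ek} replace $g$ by concave functions $g_k:[0,\infty)\to[0,1]$ with $g_k(t)\to1$ for every $t>0$. Then Theorems \ref{comp} and \ref{gamma} hold with the limit
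\[
\int_\Omega\tfrac12Q(e(u))\,dx+\Hs(J_u\setminus\partial\cP)+\Hs(\partial\cP)
\]
for $u\in GSBD^2(\Omega)$, and $+\infty$ otherwise.
\end{theorem}

\begin{rem}
(i) The energy of \cite{F1} corresponds to $d=2$ and $g_k\equiv1$.

(ii) All scalings $g_k=g(\cdot/\rho_k)$ of a cohesive law are now understood. For $\rho_k\to0$ the limit is Griffith's energy. For $\rho_k\to\rho\in(0,\infty)$ Theorem \ref{gamma} applies, since $g_k/g(\cdot/\rho)\to1$ uniformly. For $\rho_k\to\infty$ piecewise constant displacements have vanishing cost and the limit is zero.

(iii) Linear growth in \eqref{W} is the borderline. If $W(F)=o(|F|)$, then for fixed $k$ a jump across a plane can be smoothed at arbitrarily small cost, and compactness fails.
\end{rem}

\section{Preliminaries}

\subsection{$BD$ and $GBD$ functions}

We refer to \cite{AFP} for $BV$ functions, Caccioppoli partitions and Reshetnyak's theorems. Recall that $\Hs$-a.e.\ point of $\Omega$ either has density one for some $P_j$ or lies in exactly two of the sets $\partial^*P_j$. For a measure $\gamma$ and a positively one-homogeneous $\phi$ we write $\phi(\gamma)=\phi(d\gamma/d|\gamma|)\,|\gamma|$.

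On a ball $B$, the space $BD$ embeds compactly in $L^1$, and each $v\in BD(B)$ lies within $C|Ev|(B)$ of an infinitesimal rigid motion in $L^{d/(d-1)}$. Moreover, $v$ is a.e.\ differentiable in the $L^1$ sense; see \cite{ACD}. By \cite{DPR}, $dE^sv/d|E^sv|$ is of the form $b\odot\xi$ at $|E^sv|$-a.e.\ point. If $\Pi$ is linear and $\Pi(b\odot\xi)\neq0$ for all $b,\xi\ne0$, then $\Pi E$ is elliptic. The Calder\'on--Zygmund theorem and mollification then give, for compactly supported $v\in BD(\R^d)$,
\begin{equation}\label{CZ}
|\{|\nabla v|>t\}|\le Ct^{-1}|\Pi Ev|(\R^d).
\end{equation}

A function $u\in GBD(\Omega)$ has an approximate symmetric gradient $e(u)$ and a rectifiable jump set \cite{DM}. It also has a matrix-valued Cantor part $E^cu$, which is singular to $\Ld$ and vanishes on sets that are $\sigma$-finite for $\Hs$ \cite{DD}. These objects determine the derivatives of the slices $t\mapsto u(x+t\xi)\cdot\xi$ as in $BD$, and
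\[
\lambda_u=|e(u)|\Ld+|E^cu|+\min\{|[u]|,1\}\,\Hs\res J_u
\]
is finite. We put $J^1_u=\{|[u]|\ge1\}$. The space $GSBD^2$ is characterized by $E^cu=0$, $e(u)\in L^2$ and $\Hs(J_u)<\infty$. If $u^n\to u$ a.e., with $u$ finite a.e., and $\lambda_{u^n}(\Omega)$ is bounded, then $u\in GBD(\Omega)$ \cite[Section 11]{DM}.

Let $\Hs_\infty(V)$ be the infimum of $\sum_ir_i^{d-1}$ over covers of $V$ by open balls of radii $r_i$. For a ball $B$ of fixed radius, the pairs $(x,x')\in B^2$ whose segment meets $V$ have measure at most $C\Hs_\infty(V\cap B)$, and $\iint_{B^2}\int_{[x,x']}w\le C\int_Bw$ for $w\ge0$. For $y\in BV$ let
\[
m_y=D(\nabla y)\Ld+|D^sy| .
\]
Slicing yields, for Borel sets $V$ and $t>0$,
\begin{equation}\label{seg}
\big|\{(x,x')\in B^2:|y(x)-y(x')|>|x-x'|+t\}\big|\le C\Hs_\infty(V\cap B)+Ct^{-1}m_y(B\setminus V).
\end{equation}
If $y\in GBD$ and $V\supset J^1_y$, the same bound, with $\lambda_y$ in place of $m_y$, holds for the pairs with $|(y(x)-y(x'))\cdot(x-x')|>t$.

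We often use that an affine map which is bounded by $t$ on a fixed fraction of a ball is bounded by $Ct$ on the whole ball.

\subsection{Rigidity estimates}

By \cite{FJM}, each $z\in H^1(B_1;\R^d)$ admits $R\in SO(d)$ with $\|\nabla z-R\|_{L^2}\le C\|D(\nabla z)\|_{L^2}$. We first record a consequence.

\begin{lemma}\label{weak}
Let $z\in BV(B_1;\R^d)$ and let $\Sigma$ be a Borel set. There are rigid motions $a,a'$ with
\begin{align}
\int_{B_1}|z-a|+\min\{|\nabla z-\nabla a|^2,1\}&\le Cm_z(B_1),\label{w1}\\
\int_{B_1}\min\{|z-a'|,1\}+\min\{|\nabla z-\nabla a'|^2,1\}&\le C\big(m_z(B_1\setminus\Sigma)+\Hs(\Sigma)\big).\label{w2}
\end{align}
\end{lemma}

\begin{proof}
Let $s=m_z(B_1)$. By Poincar\'e's inequality we may suppose $s\le1$. Lipschitz truncation (see \cite[Theorem 5.34]{AFP}) gives a $C$-Lipschitz map which equals $z$ outside a set of measure $Cs$. Applying \cite{FJM} to it we find a rotation, say $\Id$, with $\int\min\{|\nabla z-\Id|^2,1\}\le Cs$. Since
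\[
|\sym F-\Id|\le C\big(D(F)+\min\{|F-\Id|^2,1\}\big),
\]
the symmetrized derivative of $z-\id$ has mass at most $Cs$. Its full derivative has mass at most $C\sqrt s$. Thus $z-\id$ is within $Cs$ in $L^1$ of some $Ax+b$ with $A$ skew and $|A|\le C\sqrt s$. Then $a(x)=e^Ax+b$ satisfies \eqref{w1}.

Now let $s$ be the bracket in \eqref{w2}. By \eqref{seg} there is $b$ with $|\{|z-b|>3\}|\le Cs$. Let $\pi$ be smooth, compactly supported and equal to the identity on $B_4$. Then $m_{\pi(z-b)}(B_1)\le Cs$, and we apply \eqref{w1} to $\pi(z-b)$.
\end{proof}

The term $\Hs(\Sigma)$ is much larger than the displacements we want to resolve, so it has to be removed. Let $U$ be open, $V$ Borel, and $m$ a finite measure on $U$ with $m\ge c\Ld$ for some $c>0$. We call $(y,m,V)$ \emph{controlled} on $U$ in either of the cases
\begin{itemize}
\item[(N)] $y\in BV(U;\R^d)$ and $m_y\le m$ on $U\setminus V$;
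\item[(L)] $y\in GBD(U)$, $\lambda_y\le m$ and $J^1_y\subset V$.
\end{itemize}
A \emph{motion} means a rigid motion in case (N), and an infinitesimal one in case (L).

\begin{proposition}\label{KP}
For each $\eta>0$ there are $\theta,C>0$, depending only on $d$ and $\eta$, with the following property. If $(y,m,V)$ is controlled on $B_{20r}$ and $\Hs_\infty(V\cap B_{20r})\le\theta r^{d-1}$, then there is a motion $a$ such that
\[
|y-a|\le Cr^{1-d}m(B_{20r}\setminus V)
\]
on $B_r$ outside a set of measure at most $\eta r^d$.
\end{proposition}

\begin{proof}
Let $r=1$ and $s=m(B_{20}\setminus V)>0$. We choose first $K$ large and then $\theta$ small. Terms $o(1)$ tend to zero with $\theta$, uniformly in the triple.

\emph{Step I: Reference points.} Suppose a property holds for all pairs in $B_1^2$ outside a set of small measure $\beta$. By Fubini's theorem there are points $x_0,\dots,x_d$, close to $0,e_1/2,\dots,e_d/2$, such that it holds for all $(x_i,x_j)$, and for all $(x,x_i)$ with $x$ outside a set of measure $C\beta$. These points can be chosen outside any given set of small measure.

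In case (L), take the property $|(y(x)-y(x'))\cdot(x-x')|\le Ks$, so that $\beta\le C(\theta+1/K)$. The affine interpolant of the values $y(x_i)$ has strain $O(Ks)$. After subtracting a motion we therefore have $|y(x_i)|\le CKs$. The conditions on the pairs $(x,x_i)$ give $|y(x)|\le CKs$, which settles case (L).

In case (N) with $s\ge\theta^2$, \eqref{seg} gives $b$ such that $|y-\id-b|\le3+Ks\le(3\theta^{-2}+K)s$ outside a set of measure $C(\theta+1/K)$. So assume $s<\theta^2$.

\emph{Step II: Smoothing.} After a truncation at a high level, we may suppose that $y$ is bounded. Cover $V\cap B_{20}$ by open balls with $\sum r_i^{d-1}\le2\theta$, replace $y$ by $\id$ on their union, and let $\Sigma$ be the essential boundary of this union. We have changed $y$ on a set of measure $o(1)$, and now $\Hs(\Sigma)\le C\theta$ and $m_y(B_{20}\setminus\Sigma)\le Cs$. By \eqref{w2}, after a rigid motion $y-\id=o(1)$ in measure.

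Put $h=s/\theta\le\theta$. For the balls $B^i$ of radius $2\sqrt d\,h$ centred in $h\mathbb Z^d\cap B_{11}$ let
\[
s_i=h^{-d}m_y(B^i\setminus\Sigma)+h^{1-d}\Hs(\Sigma\cap B^i).
\]
Then $\sum_ih^ds_i\le Cs$. By \eqref{w2} there are rigid motions $a_i$ with $\int_{B^i}\min\{|y-a_i|,h\}\le Ch^{d+1}s_i$. Let $z=\sum_i\varphi_ia_i$, where $(\varphi_i)$ is a smooth partition of unity subordinate to $(\frac12B^i)$ with $|\nabla\varphi_i|\le C/h$. For a small dimensional constant $c_0$ set
\[
G=B_{10}\setminus\bigcup\nolimits_{s_i>c_0}\overline{B^i}.
\]
At most $C\theta h^{1-d}$ balls are removed. If $s_i,s_j\le c_0$ and the half balls meet, then $|a_i-a_j|\le Ch(s_i+s_j)$ on $B^i$. It follows that $D(\nabla z)\le\frac12$ on $\bar G$, and that
\[
\int_GD(\nabla z)\le Cs,\qquad \Hs(\partial G\cap B_{10})+|B_{10}\setminus G|\le C\theta,\qquad|G\cap\{|y-z|>s\}|\le Ch .
\]

\emph{Step III: Lifting segments.} Let $N(p)=\#(G\cap z^{-1}(p))$. The area formula and Piola's identity give
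\[
\int N\operatorname{div}\varphi=\int_{\partial^*G}\varphi(z)\cdot(\operatorname{cof}\nabla z)\nu\,d\Hs
\]
for test fields $\varphi$, so $N$ is bounded in $BV$. Also $\int N\varphi=\int_G\varphi(z)\det\nabla z=\int_{B_{10}}\varphi+o(1)$ for each test function. By compactness, $\|N-1\|_{L^1(B_2)}=o(1)$. Consequently, for any small fixed $c_1$, the set
\[
A=\{x\in G\cap B_1:\ |z(x)-x|\le c_1,\ N(z(x))=1\}
\]
satisfies $|B_1\setminus A|=o(1)$.

Let $x,x'\in A$, and suppose that $[z(x),z(x')]$ misses $z(\partial G\cap B_{10})$, a set of content at most $C\theta$. Lift this segment through the local diffeomorphism $z$, starting at $x$. The lift has length at most $8$, so it never reaches $\partial G$. It ends at $x'$, because $N(z(x'))=1$. The operator norm of $(\nabla z)^{-1}$ is at most $1+2D(\nabla z)$, and hence
\[
|x-x'|\le|z(x)-z(x')|+2\int_{[z(x),z(x')]}w,\qquad w(p)=\sum_{x''\in G\cap z^{-1}(p)}D(\nabla z(x'')).
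\]
Here $\int w\le Cs$. Since $z$ is injective on $A$ with Jacobian at least $2^{-d}$, we may estimate the measure of exceptional pairs in the image. For the opposite inequality we integrate along segments contained in $G$. We obtain
\[
\big||z(x)-z(x')|-|x-x'|\big|\le Ks
\]
for all pairs outside a set of measure $C/K+o(1)$.

Choose reference points in $A$ as in Step I, and define $F$ by $F(x_i-x_0)=z(x_i)-z(x_0)$. Then $\det F>0$, and polarization gives $D(F)\le CKs$. It also gives $F^T(z(x)-z(x_0))=x-x_0+O(Ks)$ outside a set of measure $C/K+o(1)$. This proves the claim.
\end{proof}

\subsection{Removal of large jumps}

For a finite measure $\mu$ on $\R^d$ consider the open sets
\[
U_s(\mu)=\{x:\mu(B_t(x))>st^{d-1}\text{ for some }t>0\}.
\]
Vitali's lemma gives a countable union $\omega$ of closed balls with
\begin{equation}\label{vit}
U_s\subset\omega\subset U_{s/C},\qquad\sum\nolimits_ir_i^{d-1}\le C\mu(\R^d)/s .
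\end{equation}
Almost every line in a given direction meets only finitely many of these balls. By slicing, if a $BV$ or $GBD$ function $v$ vanishes a.e.\ outside $\omega$, then $Dv$, respectively $\lambda_v$, is concentrated on $\omega$. Furthermore,
\begin{equation}\label{vit2}
\Hs_\infty(U_s\cap B_t(x))\le C\mu(B_{2t}(x))/s\qquad\text{for }x\notin U_{s/C},\ t>0 .
\end{equation}
Indeed, the radii which witness that points of $B_t(x)$ lie in $U_s$ are then smaller than $t$.

\begin{lemma}\label{trunc}
There is $\theta_0=\theta_0(d)>0$ with the following property. Let $(y,m,V)$ be controlled on $B_{2r}$. Let $F$ be closed, with $|F\cap B_r|>0$ and $\Hs_\infty(V\cap B_t(x))\le\theta_0t^{d-1}$ for all $x\in F$, $t>0$. Then $y$ agrees a.e.\ on $F\cap B_r$ with a function $z$, which lies in $BV(B_r)$ in case (N) and in $BD(B_r)$ in case (L). In case (N),
\[
m_z(O\cap B_r)\le Cm(O\cap B_{2r}\setminus V)\qquad\text{for all open }O\supset\R^d\setminus F.
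\]
\end{lemma}

\begin{proof}
Let $r=1$ and $\varrho=\frac1{100}\max\{h,\dist(\cdot,F)\}$ for small $h$. Take a maximal family of balls $B^i=B_{\varrho(x_i)}(x_i)$, $x_i\in B_1$, such that the $\frac1{10}B^i$ are disjoint. The balls $\frac14B^i$ cover $B_1$. The balls $20B^i$ lie in $B_2$, have bounded overlap, and have comparable radii when they meet. Each $20B^i$ lies in a ball of comparable radius centred in $F$, so Proposition \ref{KP}, with a small fixed $\eta$, provides motions $a_i$.

Let $z_h=\sum\varphi_ia_i$, with a Whitney partition of unity subordinate to $(\frac12B^i)$. If $\frac12B^i$ meets $\frac12B^j$, then
\[
|a_i-a_j|\le C\varrho(x_i)^{1-d}m\big((20B^i\cup20B^j)\setminus V\big)\quad\text{on }B^i .
\]
Each $20B^i$ either misses $F$ or has diameter at most $h$. Hence, for $O'\Subset O$ and small $h$,
\begin{equation}\label{zh}
\int_{O'\cap B_1}D(\nabla z_h)\le Cm(O\cap B_2\setminus V).
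\end{equation}
In case (L) the same holds for $|e(z_h)|$. Moreover, $z_h(x)\to y(x)$ at each $x\in F\cap B_1$ where $y$ is approximately continuous and $m(B_t(x))=O(t^d)$. Taking $O=\R^d$, we see that a subsequence converges in $L^1(B_1)$ to a function $z$ in $BV$, respectively $BD$.

Consider case (N). The distance from the convex hull of $SO(d)$ is convex, with recession function $|\cdot|$. So \eqref{zh} bounds $|D^sz|(O\cap B_1)$. In $B_1\setminus F$ the second derivatives of $z_h$ are locally bounded, so \eqref{zh} also bounds the integral of $D(\nabla z)$ there. Finally, $\nabla z=\nabla y$ a.e.\ on $F\cap B_1$, and $|V\cap F|=0$ because $F$ contains no density point of $V$.
\end{proof}

\begin{corollary}\label{lusin}
Let $u\in GBD(\Omega)$. Up to an $\Hs$-null set, $\Omega\setminus J_u$ is a countable union of Borel sets $Z$ with the following property. There are a ball $B$ with $Z\subset B\Subset\Omega$ and $w\in BD(B)$ such that $\lambda_{u-w}(Z)=0$ and $\{u\ne w\}$ has density zero at each point of $Z$.
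\end{corollary}

\begin{proof}
For each rational ball $B$ with $2B\subset\Omega$ let $V=J^1_u\cap2B$, $\mu=\Hs\res V$ and $F=\R^d\setminus U_s(\mu)$, with $s=s(d)$ small. For $K=K(d)$ large, let $Z$ consist of the points $x\in B\setminus(J_u\cup U_{s/K})$ with $\mu(B_t(x))=o(t^{d-1})$. These sets cover $\Hs$-almost all of $\Omega\setminus J_u$. If $Z\neq\emptyset$, then $|F\cap B|>0$ by \eqref{vit2}, and Lemma \ref{trunc} gives $w$. Its two properties follow from \eqref{vit} and \eqref{vit2}.
\end{proof}

\subsection{Concentrations of strains}

We denote by $\gamma^a$ the density of the absolutely continuous part of a measure $\gamma$.

\begin{proposition}\label{conc}
Let $\phi:\R^{d\times d}_{\rm sym}\to\R$ be convex and positively one-homogeneous, with $\phi(b\odot\xi)\ge0$ for all $b,\xi$. Let $(v_k)$ be bounded in $BD(U)$, and suppose that
\[
Ev_k=H_k\Ld+\gamma_k+\rho_k,
\]
where $(H_k)$ is equi-integrable, $(\rho_k)$ is bounded, and $\gamma^a_k\to0$ in measure. Then, for $\zeta\in C^1_c(U;[0,1])$,
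\[
\liminf_k\int\zeta\,d\phi(\gamma_k)\ge-\operatorname{Lip}(\phi)\limsup_k|\rho_k|(U).
\]
\end{proposition}

\begin{proof}
By the biting lemma, along a subsequence $\rho_k^a$ is the sum of an equi-integrable part and a part which tends to zero in measure, with disjoint supports. So we may assume $\rho_k=0$. Passing to $\zeta v_k$, it suffices to prove $\liminf\phi(\gamma_k)(\R^d)\ge0$ for the class $\mathcal C$ of such sequences on $\R^d$ with uniformly bounded supports.

Let $\kappa\ge0$ be the least number such that $\psi=\phi+\kappa|\cdot|$ satisfies $\liminf\psi(\gamma_k)(\R^d)\ge0$ throughout $\mathcal C$. Suppose that $\kappa>0$, and write $\phi^-=\max\{-\phi,0\}$.

\emph{Step I.} We claim that for each $K$ there is $\tau>0$ as follows. If $v\in BD(B_2)$ and
\[
|Ev|(B_2)\le K,\qquad\phi^-(Ev)(\bar B_1)\ge\tfrac12,\qquad\int_{B_2}\min\{|e(v)|,1\}\le\tau,
\]
then there is $v'$ with $v'-v$ compactly supported, $|Ev'|(B_2)\le2K+1$ and $\psi(Ev')(B_2)\le\psi(Ev)(B_2)-\tau$.

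Otherwise take counterexamples $v^n$ for $\tau=1/n$. After subtracting infinitesimal rigid motions, a subsequence converges in $L^1$ to some $v$. Testing with $v^n+\chi(v-v^n)$, where $\chi\in C^1_c(B_2;[0,1])$, gives
\[
\limsup_n\int\chi\,d\psi(Ev^n)\le\int\chi\,d\psi(Ev).
\]
Both summands of $\psi$ are lower semicontinuous and $\kappa>0$. Thus $\chi Ev^n\to\chi Ev$ strictly, and Reshetnyak's continuity theorem gives $\phi^-(Ev)(\bar B_1)\ge\frac12$.

By \cite{DPR}, $\phi^-(E^sv)=0$. So there is a point, taken as the origin, at which $v$ has an $L^1$ tangent affine map $l$, whose strain $A$ satisfies $\phi(A)<0$ and $|Ev-A\Ld|(B_r)=o(r^d)$. No nonzero multiple of $A$ is of the form $b\odot\xi$. Hence \eqref{CZ} applies to the projection $\Pi$ onto $A^\perp$. Use it for a cut-off of $v^n-l$ and let $n\to\infty$. Since $e(v^n-l)\to-A$ in measure, we get the contradiction
\[
|B_{r/2}|\le C|\Pi Ev|(B_r)+Cr^{-1}\int_{B_r}|v-l|=o(r^d).
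\]

\emph{Step II.} Let $0<\eta<\kappa/2$. By minimality of $\kappa$ there is a sequence in $\mathcal C$ with $|\gamma_k|(\R^d)=1$ and $\psi(\gamma_k)(\R^d)\le\eta$. Then $\mu_k=\phi^-(\gamma_k)$ has mass at least $\kappa/2$. Choose $t_k\to\infty$ so slowly that $\int\min\{|\gamma^a_k|,t_k\}\to0$.

Outside a set of $\mu_k$-measure $o(1)$, each point $x$ has a largest radius $r>0$ with $\mu_k(\bar B_r(x))\ge t_kr^d$, and equality holds at that radius. By Vitali's lemma and maximality of the radii, there are finitely many such balls $B^i$, with $2B^i$ disjoint, such that
\[
c_0\le\sum\nolimits_it_kr_i^d\le C,\qquad c_0=c(d)\kappa .
\]
In particular $|\bigcup_i2B^i|\to0$, so the integral of $|H_k|$ over this union tends to zero.

Let $K=8/c_0$ and take $\tau$ from Step I. By Chebyshev's inequality, for large $k$ the functions $v_k(x_i+r_i\,\cdot)/(t_kr_i)$ satisfy the hypotheses of Step I for a subfamily with $\sum t_kr_i^d\ge c_0/2$. Perform the replacement in these balls $2B^i$, and put $H_k=0$ there. We obtain a sequence in $\mathcal C$ with $\limsup\psi(\gamma_k')(\R^d)\le\eta-\tau c_0/2$. As $\tau$ and $c_0$ do not depend on $\eta$, this is negative for small $\eta$, a contradiction.
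\end{proof}

\section{Compactness of rescaled configurations}

Let $U$ be a bounded Lipschitz domain, $\delta_k\to0$, $y_k\in SBV(U;\R^d)$, and let $\Sigma_k\subset U$ be Borel sets. In this section and the next we assume only that
\begin{equation}\label{muk}
\mu_k:=\Hs\res\Sigma_k+\delta_k^{-1}m_{y_k}\res(U\setminus\Sigma_k)+\Ld\res U\quad\text{has bounded mass}.
\end{equation}
By \eqref{W} and \eqref{g}, sequences of bounded energy satisfy this with $\Sigma_k=\{|[y_k]|>M\delta_k\}$, for any $M>0$. Theorem \ref{comp} is therefore a special case of Proposition \ref{comp2} below.

For a dyadic cube $q$ of side $\ell$, let $B_q$ be the concentric ball of radius $3\sqrt d\,\ell$, let $q^*=20B_q$, and put $s_k(q)=\ell^{1-d}\mu_k(q^*)$. Suppose that $q^*\subset U$ and $s_k(q)\le\theta$, where $\theta=\theta(d)$ is small. Proposition \ref{KP}, applied on $B_q$ with a small fixed exceptional fraction, gives a rigid motion $a^k_q$. If two such cubes are neighbours of equal size, or parent and child, then
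\begin{equation}\label{nb}
|a_q^k-a^k_{q'}|\le C\delta_k\big(s_k(q)+s_k(q')\big)\quad\text{on }q\cup q'.
\end{equation}
In the same way we compare $a^k_q$ with the motion obtained for a smaller exceptional fraction. Thus for each $\eta>0$ there is $\theta_\eta\in(0,\theta]$ such that
\begin{equation}\label{eta}
s_k(q)\le\theta_\eta\quad\Longrightarrow\quad\big|q\cap\{|y_k-a_q^k|>C_\eta\delta_ks_k(q)\}\big|\le\eta|q| .
\end{equation}

\begin{proposition}\label{comp2}
Under \eqref{muk}, a subsequence of $(y_k)$ converges on $U$ in the sense of Definition \ref{conv}.
\end{proposition}

\begin{proof}
Let $\mu_k\overset*\rightharpoonup\mu$ on $\R^d$, and put $s(q)=\ell^{1-d}\mu(\overline{q^*})$. Let $\mathcal G$ be the countable family of dyadic cubes with $q^*\subset U$ and $s(q)<\theta$. Along a subsequence, $|a_q^k-a^k_{q'}|/\delta_k$ converges in $[0,\infty]$ for all $q,q'\in\mathcal G$. Finiteness of the limit is an equivalence relation. Number its classes by $j\ge1$, and let $T^k_j=a^k_q$ for one cube $q$ of class $j$. Along a further subsequence, for every $q$ of class $j$,
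\[
\delta_k^{-1}\big((T^k_j)^{-1}\circ a_q^k-\id\big)\to\alpha_q,
\]
where $\alpha_q$ is an infinitesimal rigid motion.

On cubes of side $\ell=2^{-n}$ set $(u^n,\iota^n)=(\alpha_q,j)$ if $q\in\mathcal G$ has class $j$, and $(u^n,\iota^n)=(0,0)$ otherwise. At most $C\ell^{1-d}$ cubes of the second kind meet $U$. By \eqref{nb}, neighbours in $\mathcal G$ have the same class, and
\[
\Hs(J_{\iota^n}\cap U)+\lambda_{u^n}(U)\le C.
\]
For a.e.\ $x$ the cubes containing $x$ satisfy $s(q)\le C_x\ell$. By \eqref{nb} again, $\iota^n(x)$ is eventually a positive constant, and $u^n(x)$ converges. The limit $u$ lies in $GBD(U)$. By lower semicontinuity of perimeter, the sets $P_j=\{\lim_n\iota^n=j\}$ form a Caccioppoli partition; we discard the null ones.

Finally, let $q$ have class $j$ and $s(q)<\theta_\eta$. By \eqref{eta}, for large $k$ the function in Definition \ref{conv}(i) is within $2C_\eta s(q)$ of $\alpha_q$ outside a fraction $\eta$ of $q$. Sum over one generation, let $n\to\infty$, and then let $\eta\to0$. This gives (i), and (ii) holds by construction.
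\end{proof}

\section{The limiting partition and its segmentation energy}

Along a segment which avoids $\Sigma_k$, distances can typically grow only by $O(\delta_k)$. They could, however, shrink through rotations. We show that this does not happen, although the area of $\Sigma_k$ is not assumed small. Let $R_k(x)$ be a measurable choice of a rotation nearest to $\nabla y_k(x)$.

\begin{proposition}\label{uncut}
Assume \eqref{muk} with $[0,1]^d\subset U$. Let $t_k\to0$ with $t_k/\delta_k\to\infty$, and put $w_k=(y_k-\id)\cdot e_d$. Let $L_k\subset(0,1)^{d-1}$ be measurable. Suppose that for $p\in L_k$ the segment $\{p\}\times(0,1)$ misses $\Sigma_k$, and that $|w_k|\le t_k$ a.e.\ on it. Then
\[
t_k^{-1}\chi_{L_k}(p)\,|Dw_k(p,\cdot)|\big((0,1)\big)\to0\quad\text{in measure}.
\]
\end{proposition}

\begin{proof}
Put
\[
n_k=1-e_d\cdot R_ke_d=\tfrac12|R_k^Te_d-e_d|^2 .
\]
On the segments in question, $Dw_k(p,\cdot)=-n_k\mathcal L^1$ up to an error whose mass, integrated in $p$, is $O(\delta_k)$.

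Fix $\eta>0$; constants may depend on it. Remove from $L_k$ all dyadic $(d-1)$-dimensional subcubes of the unit cube in which $L_k$ occupies a fraction at most $2\eta$. Remove also the points where the Hardy--Littlewood maximal function of the projection of $\mu_k$ exceeds $C/\eta$. The remaining set $L'_k$ satisfies $|L_k\setminus L_k'|\le3\eta$. With $A_k=L'_k\times(0,1)$ we have
\begin{equation}\label{upreg}
\mu_k(B_r(x))\le Cr^{d-1}\qquad(x\in A_k,\ r>0).
\end{equation}
It suffices to show that $\int_{A_k}n_k=o(t_k)$.

\emph{Step I: Averaged rotations.} Call a proper dyadic subcube $q$ of the unit cube good if $q^*\subset U$ and $s_k(q)\le\theta_\eta$. Let $h\in[\delta_k,2\delta_k)$ be dyadic. Let $\ell(x)\in[h,1]$ be the side of the smallest dyadic cube of side at least $h$ which contains $x$ and is not good. Counting such cubes gives
\begin{equation}\label{count}
|\{x\in(0,1)^d:\ell(x)=\ell\}|\le C\ell .
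\end{equation}
If $\ell(x)>h$, let $q(x)\ni x$ be the good cube of side $\ell(x)/2$, and put $\bar R_k(x)=\nabla a^k_{q(x)}$. Otherwise put $\bar R_k(x)=\Id$. We claim that
\begin{equation}\label{Rbar}
\int_{(0,1)^d}|R_k-\bar R_k|^2\le C\delta_k .
\end{equation}
The set $\{\ell(x)=h\}$ is handled by \eqref{count}. On a good cube $q$ of side $h$, apply \eqref{w2} on $B_q$. The resulting rotation differs from $\nabla a^k_q$ by at most $Cs_k(q)$, so $\int_q|R_k-\nabla a_q^k|^2\le Ch^ds_k(q)$. These terms sum to at most $Ch$. For the good cubes $q$ of side $\ell$ with good parent $\hat q$, \eqref{nb} gives
\[
\sum\nolimits_q\ell^d|\nabla a^k_q-\nabla a^k_{\hat q}|^2\le C\delta_k^2/\ell .
\]
The square roots of these bounds sum over dyadic $\ell\ge h$ to at most $C\sqrt{\delta_k}$. This proves \eqref{Rbar}. We may therefore replace $n_k$ by $\bar n_k=\frac12|\bar R_k^Te_d-e_d|^2$.

\emph{Step II: Small and large scales.} Let $x\in A_k$ with $\ell(x)>h$. By \eqref{eta} and the definition of $L'_k$, there is a set
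\begin{equation}\label{Gk}
G\subset q(x)\cap(L_k\times(0,1)),\qquad|G|\ge\eta|q(x)|,\qquad|y_k-a^k_{q(x)}|\le C\delta_k\ \text{ on }G.
\end{equation}
The affine function $(a^k_{q(x)}-\id)\cdot e_d$ is bounded by $Ct_k$ on $G$. Hence $\bar n_k(x)\le Ct_k^2/\ell(x)^2$. By \eqref{count}, the points of $A_k$ with $\ell(x)\notin[t_k/K,Kt_k]$ contribute at most $Ct_k/K$ to the integral. The remaining points have measure at most $CKt_k$. So it is enough to prove that, for fixed $K$, $\bar n_k\to0$ uniformly on them.

\emph{Step III: The scale $t_k$.} Take such points $x_k$ with $\bar n_k(x_k)\to n_*$. Translate and dilate domain and target so that $q(x_k)$ becomes $(0,1)^d$, and keep the notation. Fix $N\in\mathbb N$. Along a subsequence, the rescaled segments contain a fixed interval $I\supset(0,1)$ of length $N$, and $|w_k|\le2K$ on them. By \eqref{upreg}, condition \eqref{muk} holds on $(0,1)^{d-1}\times I$, with a rescaled parameter at most $2K\delta_k/t_k\to0$.

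Proposition \ref{comp2} gives a partition $(P_i)$ and motions $T^k_i$ such that, along a subsequence, $y_k-T^k_i\to0$ a.e.\ on $P_i$. We may assume that $\nabla T_i^k\to R^i$, and that each $T_i^k-T_{i'}^k$ converges or tends to infinity. For some $j$, the rescaled sets in \eqref{Gk} meet $P_j$ in measure bounded below along a subsequence. Thus $n_*=1-e_d\cdot R^je_d$. It also follows that a set of vertical lines of positive measure meet $P_j$ in positive length and lie over $L_k$ for infinitely many $k$.

Choose a generic line of this kind. The partition cuts it into finitely many intervals, and $y_k-T_i^k\to0$ a.e.\ on the respective intervals. We may have arranged beforehand that the slicing errors tend to zero on a.e.\ line. For those infinitely many $k$ we then have $|y_k(x)-y_k(x')|\le|x-x'|+o(1)$ on the line. So $T^k_i-T^k_{i'}\to0$ at each point where the line passes from $P_i$ to $P_{i'}$. If $R^i\neq R^{i'}$, the zero set of $\lim(T_i^k-T_{i'}^k)$ has codimension at least two, and a generic line misses it. Therefore all intervals carry the rotation $R^j$, and
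\[
w_k(x)-w_k(x')\to-n_*(x_d-x_d')
\]
on the line. This gives $n_*N\le4K$. Since $N$ is arbitrary, $n_*=0$.
\end{proof}

\begin{corollary}\label{segm}
Assume \eqref{muk} on $\Omega$. If $y_k\to(u,\cP)$ and $\Hs\res\Sigma_k\overset*\rightharpoonup\mu_\Sigma$, then $\mu_\Sigma\ge\Hs\res\partial\cP$.
\end{corollary}

\begin{proof}
Fix $i\ne j$ and normalize $T^k_i=\id$. Let $\tau_k=|T^k_j-\id|$, so that $\tau_k/\delta_k\to\infty$. Along a subsequence, $\tau_k\to\tau\in[0,\infty]$ and $(T^k_j-\id)/\tau_k\to\alpha\neq0$. Then $(y_k-\id)/\tau_k$ tends a.e.\ to $0$ on $P_i$ and to $\alpha$ on $P_j$. For a rotation $R$, the two largest singular values of $R-\Id$ coincide. Hence $\nabla\alpha$ does not have rank one, and $\Hs(\{\alpha=0\})=0$.

Take a generic $x_0\in\Omega\cap\partial^*P_i\cap\partial^*P_j$ with normal $\nu$, and a unit vector $\xi$ near $\nu$ with $\alpha(x_0)\cdot\xi\ne0$. There are arbitrarily small cubes $q_r$ of side $r$ centred at $x_0$ whose two faces normal to $\xi$ lie in $P_i$ and in $P_j$, up to area $o(r^{d-1})$. We choose them so that the above convergence holds a.e.\ on these faces.

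Let $L_k$ be the family of segments in direction $\xi$ which join the two faces, start in $P_i$, end in $P_j$, and miss $\Sigma_k$. Discard a subfamily of vanishing measure. On the remaining segments, $w_k=(y_k-\id)\cdot\xi$ has end values of size $O(\tau_k)$, which differ by at least $c\tau_k$, with $c>0$ independent of small $r$. Moreover, $w_k$ is nonincreasing and $2$-Lipschitz up to an error $o(\tau_k)$.

If $\tau>0$, this forces $|L_k|\to0$ once $2r<c\tau$. If $\tau=0$, we have $|w_k|\le C\tau_k$ on the segments, and Proposition \ref{uncut} gives $|L_k|\to0$. In both cases $\mu_\Sigma(\bar q_r)\ge(1-o(1))r^{d-1}$. Thus the density of $\mu_\Sigma$ with respect to $\Hs\res\partial\cP$ at $x_0$ is at least $|\xi\cdot\nu|$. Let $\xi\to\nu$.
\end{proof}

\section{The effective linearized model}

Conjugating competitors in \eqref{cell} shows that $\hat g(Rb,R\nu)=\hat g(b,\nu)$ for $R\in O(d)$. Adding $(b'-b)\chi_{\{x\cdot\nu>0\}}$ to them gives
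\begin{equation}\label{lip}
|\hat g(b,\nu)-\hat g(b',\nu)|\le g(|b-b'|),\qquad\hat g(0,\nu)=0 .
\end{equation}
In particular, $\hat g$ is continuous and $\hat g(b,\nu)\le g(|b|)$.

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{gamma}(i)]
We may assume that the energies converge to a finite limit, and we pass to subsequences freely. Let
\[
\mu^s_k=g(|[y_k]|/\delta_k)\,\Hs\res J_{y_k},\qquad\bar\mu_k=\mu^s_k+\big(1+\eps_k^{-1}W(\nabla y_k)\big)\Ld,
\]
with weak$^*$ limits $\mu^s$ and $\bar\mu$. The matrices $S_k=(R_k^T\nabla y_k-\Id)/\delta_k$ are symmetric. By \eqref{W},
\begin{equation}\label{Sk}
\int_A|S_k|\le C\big(|A|\,\bar\mu_k(A)\big)^{1/2}+C\delta_k
\end{equation}
for Borel sets $A$. So $S_k\rightharpoonup S$ in $L^1$. The functions $S_k\chi_{\{|S_k|\le\delta_k^{-1/2}\}}$ converge to $S$ weakly in $L^2$, and Taylor's formula gives
\[
\liminf_k\cE_k(y_k)\ge\int_\Omega\tfrac12Q(S)+\mu^s(\Omega).
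\]
By the definition of $f$, it remains to prove
\begin{equation}\label{goal}
\mu^s\ge\sigma|e(u)-S|_*\Ld+\sigma|E^cu|_*+\hat g([u],\nu_u)\,\Hs\res(J_u\setminus\partial\cP)+\Hs\res\partial\cP .
\end{equation}
The four terms are mutually singular, so they can be treated separately. Corollary \ref{segm} with $\Sigma_k=\{|[y_k]|>M\delta_k\}$ gives $\mu^s\ge g(M)\Hs\res\partial\cP$. Letting $M\to\infty$ settles the last term.

\emph{Step I: Jump points.} Take a generic point of $J_u\setminus\partial\cP$ as the origin. It is a density point of some $P_j$, and $\bar\mu(B_r)=O(r^{d-1})$. Normalize $T_j^k=\id$. Let $q_r$ be a cube of side $r$ centred at $0$ with two faces normal to $\nu=\nu_u(0)$, and let $u_0=[u](0)\chi_{\{x\cdot\nu>0\}}$.

By Alberti's theorem \cite{Al}, every $L^1$ matrix field is the approximate gradient of an $SBV$ function whose total variation is at most $C(d)$ times the $L^1$ norm of the field. Choose such a function $\varphi_k$ on $q_r$, with mean zero and $\nabla\varphi_k=R_k-\nabla y_k$. By \eqref{Sk},
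\[
\limsup_k\delta_k^{-1}|D\varphi_k|(q_r)\le Cr^{d-1/2}.
\]
The map $z_k=y_k+\varphi_k-\delta_ku^-(0)$ has gradient in $SO(d)$. By Poincar\'e's inequality and the definition of a jump point,
\[
\limsup_k\int_{q_r}g\big(|\delta_k^{-1}(z_k-\id)-u_0|\big)=o(r^d).
\]
Fix $\eta>0$. Choose $r_k\in((1-\eta)r,r)$ such that the corresponding integral over $\partial q_{r_k}$ is $o(r^{d-1})$. Extend $z_k$ from $q_{r_k}$ by $\id+\delta_ku_0$. After dilation by $1/\delta_k$, this is a competitor in \eqref{cell}. By subadditivity of $g$,
\[
\big((1-\eta)r\big)^{d-1}\hat g([u](0),\nu)\le\mu^s(\bar q_r)+o(r^{d-1}).
\]
This gives the third term in \eqref{goal}.

\emph{Step II: Truncation at diffuse points.} Let $Z,B,w$ be as in Corollary \ref{lusin}, so that $Ew=e(u)\Ld+E^cu$ on $Z$. Put $\Lambda=\bar\mu+|S|\Ld+|Ew|$ on $B$. Take an $(\Ld+|E^cu|)$-generic point of $Z$ as the origin. It is a density point of some $P_j$, and we normalize $T^k_j=\id$. It is a Lebesgue point of the densities of $Ew-S\Ld$ and $\mu^s$ with respect to $\Lambda$. Moreover,
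\[
\Lambda_r:=\Lambda(\bar B_{2r})=o(r^{d-1}),
\]
because this fails only on a set which is $\sigma$-finite for $\Hs$. Since $\Lambda\ge\Ld$, there are radii $r\to0$ with $\Lambda_r\le C(d)\Lambda(B_{r/2})$. We use only those.

Fix $N\in\mathbb N$ and $\sigma'\in(\sigma/2,\sigma)$. Choose $M>0$ with $g(t)\ge\sigma't$ on $[0,M]$. Below, $k\to\infty$ first, and $o(\cdot)$ refers to the subsequent limit $r\to0$. Let
\[
O_n=U_{s_n}(\bar\mu_k\res B_{2r}),\qquad s_n=K^{-n-1}g(M),
\]
with $K=K(d)$ large. By rectifiability, $\Hs$-almost all jumps in $B_{2r}$ of height larger than $M\delta_k$ lie in $O_0$. Hence $(y_k,C\delta_k\bar\mu_k,O_n)$ is controlled on $B_{2r}$ for every $n$. For large $k$, some even $n<2N$ satisfies
\[
\bar\mu_k(B_{2r}\cap O_{n+2}\setminus O_n)\le2\Lambda_r/N .
\]
By \eqref{vit} there is a union of balls $\omega_k$ with $O_{n+1}\subset\omega_k\subset O_{n+2}$ and
\[
|\omega_k|\le C(\Lambda_r/s_{2N})^{d/(d-1)}=o(r^d).
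\]
By \eqref{vit2}, Lemma \ref{trunc} applies with $V=O_n$ and $F=\R^d\setminus O_{n+1}$. It yields $z_k\in BV(B_r)$ with $z_k=y_k$ and $Dz_k=Dy_k$ outside $\omega_k$, and
\[
m_{z_k}(\omega_k\cap B_r)\le C\delta_k\Lambda_r/N,\qquad m_{z_k}(B_r)\le C\delta_k\Lambda_r .
\]

Let $v_k=(z_k-\id)/\delta_k$. Let $\tilde R_k$ be a rotation nearest to $\nabla z_k$, equal to $R_k$ outside $\omega_k$. The functions $v_k$ are bounded on sets of measure bounded below. So the motion in \eqref{w1} is $\id+O(\delta_k)$, with a constant that may depend on $r$. Thus $(v_k)$ is bounded in $L^1(B_r)$, and $\int_{B_r}|\tilde R_k-\Id|^2\le C\delta_k\Lambda_r$ for large $k$. Write
\[
Ev_k=S_k\Ld+\gamma_k+\rho_k,\qquad\gamma_k=\delta_k^{-1}\Big((\sym\tilde R_k-\Id)\Ld+[y_k]\odot\nu_{y_k}\,\Hs\res(J_{y_k}\setminus\omega_k)\Big).
\]
By \eqref{Sk}, and since $\tilde R_k\to\Id$ in measure,
\[
\limsup_k|\rho_k|(B_r)\le C\Lambda_r/N+o(\Lambda_r).
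\]
For rotations, $|\sym R-\Id|\le|R-\Id|^2$. Hence $|Ev_k|(B_r)\le C\Lambda_r$ for large $k$. Also $|\gamma_k^a|\le C\delta_k|\nabla v_k|^2$, which tends to zero in measure by \eqref{CZ}.

Let $v_k\to v$ in $L^1(B_r)$. Then $|\{v\neq w\}\cap B_r|=o(r^d)$ and $|E(v-w)|(B_r)\le C\Lambda_r$. The Sobolev inequality in $BD$ and H\"older's inequality give
\begin{equation}\label{vw}
\|v-w\|_{L^1(B_r)}=o(r\Lambda_r).
\end{equation}

\emph{Step III: The sharp constant.} Consider the convex function
\[
\phi_0(A)=\operatorname{tr}A-2\lambda_{\min}(A).
\]
The eigenvalues of $b\odot\xi$ are $\frac12(b\cdot\xi\pm|b||\xi|)$ and possibly zero. So $\phi_0(b\odot\xi)=|b||\xi|=|b\odot\xi|_*$. For $R\in SO(d)$, the nonzero eigenvalues of $\sym R-\Id$ are negative and occur in pairs. So $\phi_0(\sym R-\Id)\le0$. Therefore $\sigma'\phi_0(\gamma_k)\le\mu^s_k$.

Let $Y$ be symmetric with operator norm at most one. Let $\zeta\in C^1_c(B_r;[0,1])$ equal $1$ on $B_{r/2}$, with $|\nabla\zeta|\le C/r$. Proposition \ref{conc} applies to $\phi(A)=\phi_0(A)-Y:A$. Together with \eqref{vw} it yields
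\[
\int\zeta\,Y:d(Ew-S\Ld)\le\frac1{\sigma'}\int\zeta\,d\mu^s+\frac CN\Lambda_r+o(\Lambda_r).
\]
Divide by $\int\zeta\,d\Lambda\ge c\Lambda_r$. Let $r\to0$, $N\to\infty$ and $\sigma'\to\sigma$, and take the supremum over $Y$. We obtain
\[
\sigma\Big|\frac{d(Ew-S\Ld)}{d\Lambda}(0)\Big|_*\le\frac{d\mu^s}{d\Lambda}(0).
\]
This gives the first two terms in \eqref{goal}.
\end{proof}

\subsection{Recovery sequences}

\begin{proof}[Proof of Theorem \ref{gamma}(ii)]
We encode partitions by labels. Consider pairs $X=(u,\iota)$, with $u\in GBD$ and $\iota$ an integer-valued $BV$ function, and put $\lambda_X=\lambda_u+\Hs\res J_\iota$. Pairs on $\Omega$ are extended by zero. Let $\cF(X,A)$ be the energy $\cE$ restricted to $A\cap\Omega$, with $J_\iota$ in place of $\partial\cP$. Let $\cF_0$ be the same functional with $\frac12Q$ in place of $f$. Let $\mathcal S$ consist of the pairs for which $u$ is affine and $\iota$ is constant on each cell of a finite polyhedral partition. For open $A\subset\R^d$ define
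\[
\beta(X,A)=\sup_{A'\Subset A}\ \inf\Big\{\liminf_n\cF_0(X_n,A'):\ X_n\in\mathcal S,\ X_n\to X\text{ in measure on }A'\cap\Omega\Big\}.
\]

\emph{Step I: Three estimates.} We claim that
\begin{align}
\beta(X,A_1\cup A_2)&\le\beta(X,A_1)+\beta(X,A_2),\label{b1}\\
\beta(X,A)&\le\beta(Y,A)+C\lambda_{X-Y}(A),\label{b2}\\
\beta((w,0),A)&\le\int_Af(e(w))+\sigma|E^sw|_*(A)\qquad\text{for }w\in BD(A).\label{b3}
\end{align}

For \eqref{b1}, cover $\overline{A'}$ by open sets $A_i'\Subset A_i$, $i=1,2$, and take approximating sequences $X^i_n$ on them. Each cube of a fine grid which meets $A'$ lies in some $A_i'$, and we use $X^i_n$ on it. By \eqref{lip}, the extra cost is at most $C\int\min\{|X_n^1-X^2_n|,1\}\,d\Hs$, taken over the faces in $A_1'\cap A_2'\cap\Omega$. Its average over translations of the grid tends to zero.

For \eqref{b2}, approximate $X-Y$ on a grid of side $\ell\to0$, as in Section 4. Let $m=\lambda_{X-Y}+\ell\Ld$. On cubes with $m(q^*)\le\theta\ell^{d-1}$, take the motion from case (L) of Proposition \ref{KP} and the label which occupies most of $q^*$. On the other cubes take $(0,0)$. These pairs have zero strain and converge a.e.\ to $X-Y$. Comparing neighbours as in \eqref{nb} shows that their measures $\lambda$ have mass at most $C\lambda_{X-Y}(A)+o(1)$ on $A'$. Add them to an approximating sequence for $Y$, and use \eqref{lip} and $\hat g\le1$.

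For \eqref{b3}, note that $f$ is convex and $f(A_0+B)\le f(A_0)+\sigma|B|_*$ for symmetric $A_0,B$. By mollification and interpolation, we may assume that $w$ is continuous and piecewise affine. On each simplex let $B=\sum_ib_i\xi_i\otimes\xi_i$, with $(\xi_i)$ orthonormal, be optimal in the definition of $f(e(w))$. Replace the summand $Bx$ of $w$ by $\sum_ib_i\xi_i\lfloor n\xi_i\cdot x\rfloor/n$. As $\hat g(b,\nu)\le\sigma|b|$, the jumps cost at most $\sigma|B|_*$ per unit volume in the limit $n\to\infty$.

\emph{Step II: Density.} We show that $\beta(X,\R^d)\le\cF(X,\Omega)$. Let $\lambda=\lambda_X+\Ld\res\Omega$. We claim that at $\lambda$-a.e.\ point $x$,
\begin{equation}\label{loc}
\beta(X,B_r(x))\le\cF(X,B_r(x))+o\big(\lambda(B_r(x))\big).
\end{equation}
For $Z,w$ as in Corollary \ref{lusin}, use \eqref{b2} and \eqref{b3} with $Y=(w,0)$. They bound $\beta(X,\cdot)$ by a measure which coincides with $\cF(X,\cdot)$ on $Z\setminus J_\iota$. Differentiation of measures gives \eqref{loc} a.e.\ on that set.

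At a generic jump point $x$ of $X$ in $\Omega$, there is a $C^1$ hypersurface through $x$ such that $\lambda_{X-Y}(B_r(x))=o(r^{d-1})$, where $Y$ takes the constant values $X^\pm(x)$ on its two sides. Polyhedral approximation of the hypersurface and continuity of $\hat g$ give $\beta(Y,B_r(x))\le\cF(X,B_r(x))+o(r^{d-1})$. Now \eqref{b2} implies \eqref{loc}. At jump points on $\partial\Omega$ use $\partial\Omega$ as the hypersurface; then $\beta(Y,B_r(x))=0$.

By the Vitali--Besicovitch theorem, finitely many disjoint balls on which the error in \eqref{loc} is at most $\eta\lambda(B_r(x))$, together with an open set of $\lambda$-measure at most $\eta$, cover $\R^d$. Apply \eqref{b1}, use \eqref{b2} with $Y=0$ on the last set, and let $\eta\to0$.

\emph{Step III: Nonlinear deformations.} Let $X=(w,\iota)\in\mathcal S$ and $\eta>0$. The elastic energy of $\id+\delta_kw$ converges to $\int_\Omega\frac12Q(e(w))$. Cover $\Omega\cap J_w\setminus J_\iota$, up to area $\eta$, by finitely many disjoint closed $(d-1)$-cubes $\Gamma\subset\Omega$. We take them inside the relative interiors of facets, and so small that the traces of $w$ on $\Gamma$ are within $\eta$ of constants $w^\pm$.

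For each $\Gamma$ choose a competitor $(q,\tilde y)$ in \eqref{cell} which attains $\hat g(w^+-w^-,\nu_\Gamma)$ up to $\eta$. Tile $\Gamma$, up to area $O(\delta_k)$, by the midplanes of cubes $c+\delta_kq$. In each of them replace $\id+\delta_kw$ by
\[
x\mapsto c+\delta_k\tilde y\big((x-c)/\delta_k\big)+\delta_kw^- .
\]
These cubes have total volume $O(\delta_k)$ and carry no elastic energy. On their faces, the exterior datum of the cell problem differs from $\id+\delta_kw$ by at most $C\eta\delta_k$. The resulting map $y^0_k$ thus satisfies $(y^0_k-\id)/\delta_k\to w$ in measure, and each cube costs at most $\hat g(w^+-w^-,\nu_\Gamma)+C\eta$ per unit area of its midplane.

Set $T^k_j=T_j+j\sqrt{\delta_k}\,e_1$, with $T_j=\id$ for unused labels. These motions satisfy Definition \ref{conv}(ii). The maps $y_k(x)=T^k_{\iota(x)}(y^0_k(x))$ obey
\[
\limsup_k\cE_k(y_k)\le\cF_0(X,\Omega)+C_X\eta .
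\]

Finally, given $(u,\cP)$, put $\iota_N=\min\{j,N\}$ on $P_j$. Since $\hat g\le1$, we have $\cF((u,\iota_N),\Omega)\le\cE(u,\cP)$. Steps II and III and a diagonal argument give $y_k\to(u,\cP)$ with $\limsup\cE_k(y_k)\le\cE(u,\cP)$. Part (i) gives convergence of the energies.
\end{proof}

\subsection{The surface density}

\begin{proof}[Proof of Theorem \ref{dens}]
(i) Let $y$ be a competitor. On a.e.\ line through $q$ in direction $\nu$, the function $(y-\id)\cdot\nu$ passes from $0$ to $t$, and its approximate derivative is nonpositive. So the jump heights sum to at least $t$. The claim follows from subadditivity of $g$.

(ii) Let $|b_n|\to\infty$, and let $\Omega$ be a unit cube centred at $0$ with two faces normal to $\nu$. Take recovery sequences for $b_n\chi_{\{x\cdot\nu>0\}}$ with the trivial partition. A diagonal sequence converges to $u=0$ with the partition into the two halves. Theorem \ref{gamma}(i) gives $\liminf_n\hat g(b_n,\nu)\ge1$.

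(iii) Let first $d=2$. By scaling and invariance we may take $\rho=\sqrt2$, $\nu=(1,1)/\sqrt2$ and $b=(1,-1)$. We use maps of the form
\[
y=\id+(\partial_1\psi,-\partial_2\psi).
\]
The flat crack corresponds to $\psi_0=\max\{0,x_1+x_2\}$. We modify it by inserting two grains.

For a small angle $\vartheta>0$ let
\[
x_1'=x_1\cos\vartheta+x_2\sin\vartheta,\qquad x_2'=-x_1\sin\vartheta+x_2\cos\vartheta .
\]
Put $c_\pm=\cos\vartheta\pm\sin\vartheta$ and $\kappa=2\sin2\vartheta$, and define
\[
p_1=x_1'(c_++\kappa x_2'),\qquad D_1=\{0\le x_1'\le c_-/\kappa,\ -c_+/\kappa\le x_2'\le0\}.
\]
For $\psi=p_1$, the matrix $\nabla y$ is the rotation by $-4\vartheta$. Since $p_1-(x_1+x_2)=x_2'(\kappa x_1'-c_-)$, we have $p_1\ge\psi_0$ on $D_1$, with equality on $\partial D_1$. Let $\psi_1=p_1$ in $D_1$ and $\psi_1=\psi_0$ elsewhere. As $\vartheta\to0$, $\psi_1\to\max\{0,x_1,x_1+x_2\}$ locally uniformly.

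Next let
\[
p_2=x_1+\tfrac12x_2+x_2^2-(x_1-\tfrac15)^2+\tfrac1{20},\qquad D_2=[-\tfrac1{20},\tfrac9{20}]\times[-\tfrac14,\tfrac14].
\]
For $\psi=p_2$ we have $\nabla y=-\Id\in SO(2)$. On $\partial D_2$,
\[
p_2-\max\{x_1,x_1+x_2\}=x_2^2-\tfrac12|x_2|-(x_1-\tfrac15)^2+\tfrac1{20}\le-\tfrac1{80}.
\]
Fix $\vartheta$ so small that $p_2<\psi_1$ on $\partial D_2$. Set $\psi=\max\{\psi_1,p_2\}$ in $D_2$ and $\psi=\psi_1$ elsewhere. The associated map $y$ is a competitor on a large square $q$ of side $\ell$.

The function $\psi$ is continuous and made of finitely many harmonic polynomials. Across each interface it is the maximum of the two adjacent ones. Therefore $\Delta\psi=|[\nabla\psi]|\,\Hs^1\res J_y=|[y]|\,\Hs^1\res J_y$. Since $\psi-\psi_0$ has compact support in $q$,
\begin{equation}\label{cal}
\int_{J_y\cap\bar q}|[y]|\,d\Hs^1=\Delta\psi_0(q)=\sqrt2\,\ell .
\end{equation}
Now $p_2(0,0)>0>p_2(-\frac1{20},0)$, so $p_2(s,0)=0$ for some $s\in(-\frac1{20},0)$. Near $(s,0)$ we have $\psi=\max\{0,p_2\}$, and
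\[
|\nabla p_2(s,0)|^2=(\tfrac75-2s)^2+\tfrac14>2 .
\]
Thus $|[y]|>\sqrt2$ on an arc. There $g(|[y]|)<|[y]|/\sqrt2$, while the weak inequality holds everywhere. By \eqref{cal}, $\int_{J_y\cap\bar q}g(|[y]|)<\ell$, and so $\hat g(b,\nu)<1=g(|b|)$.

For $d\ge3$, place $n$ copies of the square along the crack. Extend the displacement constantly in the other variables across a cube of side $n\ell$. The additional jumps on the boundary of the cube have area $O(n^{d-2})$, so the strict inequality persists for large $n$.
\end{proof}

\subsection{An application to brittle fracture}

\begin{proof}[Proof of Theorem \ref{brittle}]
Let $g^\rho(t)=\min\{t/\rho,1\}$. By concavity $g_k\ge g_k(\rho)g^\rho$, and $g_k(\rho)\to1$. Hence compactness follows from Theorem \ref{comp}, and the lower limit is at least the functional $\cE$ associated with $g^\rho$, for every $\rho>0$.

Let $\rho\to0$. Then $\sigma=1/\rho\to\infty$, and $f$ increases to $\frac12Q$. By dilation and Theorem \ref{dens}(ii), $\widehat{g^\rho}(b,\nu)=\widehat{g^1}(b/\rho,\nu)\to1$ for $b\ne0$. Fatou's lemma gives the lower bound. In particular, a finite lower limit forces $u\in GSBD^2(\Omega)$.

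For the upper bound we use the density theorem of \cite{CC1}. For $u\in GSBD^2(\Omega)$ it provides $u^n\in SBV\cap L^\infty$ with $\nabla u^n\in L^\infty$ such that $u^n\to u$ in measure, $e(u^n)\to e(u)$ in $L^2$, and $\Hs(J_{u^n}\triangle J_u)\to0$. With $T^k_j$ and $\iota_N$ as in Section 6.2, consider
\[
y_k(x)=T^k_{\iota_N(x)}\big(x+\delta_ku^n(x)\big).
\]
Since $g_k\le1$, the upper limit of the energies is at most $\int_\Omega\frac12Q(e(u^n))+\Hs(J_{u^n}\cup\partial\cP)$. A diagonal sequence with $n,N\to\infty$ completes the proof.
\end{proof}

\end{document}
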